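\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{OP}{Open Problem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\DE}{\mathrm{DE}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\bs}{\bar\sigma}
\newcommand{\La}{\Lambda}

\title[Uniqueness for the planar XY model]{Uniqueness of the Gibbs measure of the planar XY model at all temperatures}
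\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the XY model on $\Z^2$ has exactly one Gibbs measure at every positive temperature. This includes the critical point and the Berezinskii--Kosterlitz--Thouless phase, where uniqueness was known among translation-invariant measures. In particular, no boundary condition can pin a vortex.

The result is quantitative. For any $\gamma<1$, two arbitrary boundary conditions on a box of size $n$ induce laws on the central box of size $n^\gamma$ which are polynomially close in total variation. The same holds, on average, for all bounded stationary random ferromagnetic couplings.

The main step is a Harnack inequality for boundary conditions. It holds for arbitrary bounded ferromagnetic couplings and shows that they admit only finitely many extremal Gibbs measures. As an application, we solve an open problem of Garban and de Montgolfier on the gradients of low temperature Gibbs states.
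\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The XY model, or spin-$O(2)$ model, assigns a spin $\sigma_x\in\S^1$ to each vertex of $\Z^2$. It has no spontaneous magnetization, yet it undergoes the Berezinskii--Kosterlitz--Thouless (BKT) transition, below which correlations decay as a power law \cite{FS81}. The absence of order in this model can be formulated in three ways, of increasing strength.
\begin{enumerate}
\item \emph{Every Gibbs measure is invariant under rotations of the spins.} This is the Mermin--Wagner theorem in the form of Dobrushin and Shlosman \cite{DS75}.
\item \emph{In addition, only one Gibbs measure is translation invariant.} This was proved by Bricmont, Fontaine and Landau \cite{BFL77}; see also \cite{MMP78}. Fr\"ohlich and Pfister \cite{FP83} further excluded interfaces and other periodic states.
\item \emph{There is only one Gibbs measure.} This is classical at high temperature. To our knowledge, it has remained open throughout the BKT phase.
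\end{enumerate}

Vortices are the obstacle between (2) and (3). A boundary condition which winds around the circle forces a vortex into the domain, and one has to decide whether this vortex can stay near the origin as the domain grows. At zero temperature it can. Garban and de Montgolfier \cite[Proposition 1.4]{GdM} construct a minimizing harmonic map $\Z^2\to\S^1$ with a vortex, whereas they show that all such maps into $\S^{N-1}$, $N\ge3$, are constant. Accordingly, their regularity theory for low temperature Gibbs measures covers $N\geq 3$ and leaves the XY model open. Exponential decay of correlations, recently established at all temperatures for $N\ge3$ \cite{OAI,DHY}, is also unavailable for $N=2$.

The purpose of this paper is to prove (3). It will be useful to allow inhomogeneous couplings. Let $\La_n=\{-n,\dots,n\}^2$ and $\p\La_n=\{x:|x|_\infty=n\}$. A \emph{box} is a translate of some $\La_n$.

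\begin{definition}[Gibbs measures]
Let $\beta>0$ and let $J=(J_e)$ be a family of couplings in $[0,\beta]$, indexed by the edges of $\Z^2$. For a box $\La$ and $\bs\in(\S^1)^{\p\La}$, set
\begin{equation}\label{e.XY}
\P^{\bs}_{\La,J}[d\sigma]\propto\exp\Big(\sum_{xy\in E(\La)}J_{xy}\,\sigma_x\cdot\sigma_y\Big)\prod_{x\in\La\setminus\p\La}d\sigma_x\prod_{x\in\p\La}\delta_{\bs_x}(d\sigma_x).
\end{equation}
A probability measure on $(\S^1)^{\Z^2}$ is a \textbf{Gibbs measure} for $J$ if, for every box $\La$, the conditional law of $\sigma_{|\La}$ given the spins outside $\La\setminus\p\La$ is $\P^{\sigma_{|\p\La}}_{\La,J}$. The \textbf{XY model at inverse temperature $\beta$} is the case $J\equiv\beta$.
\end{definition}

Gibbs measures exist by compactness. Our main result is the following.

\begin{theorem}\label{th.U}
For every $\beta\in(0,\infty)$, the XY model on $\Z^2$ has exactly one Gibbs measure.
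\end{theorem}

It follows from a finite volume estimate. We measure the influence of the boundary by
\[
\Delta_J(r,n):=\sup_{\bs,\bs'}\big\|\P^{\bs}_{\La_n,J}-\P^{\bs'}_{\La_n,J}\big\|_{\La_r},
\]
where $\|\cdot\|_{\La_r}$ is the total variation distance between the laws of $\sigma_{|\La_r}$.

\begin{theorem}\label{th.Q}
For every $\beta>0$ and $\gamma\in(0,1)$, there exist $c,C>0$ such that, for $J\equiv\beta$ and all $n\ge1$,
\[
\Delta_J(n^\gamma,n)\le Cn^{-c}.
\]
More generally, let $J$ be a random family of couplings in $[0,\beta]$ with a translation-invariant law, and let $\mathbf E$ denote the average over $J$. Then $\mathbf E[\Delta_J(n^\gamma,n)]\le Cn^{-c}$, and almost surely $J$ has exactly one Gibbs measure.
\end{theorem}

\begin{remark}
The second statement covers the XY model on a bond percolation configuration. It also covers all periodic couplings, by applying a uniform random translation.
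\end{remark}

\begin{remark}
At low temperature the rate cannot be better than polynomial. Indeed, comparing $\bs$ with $-\bs$ bounds the two-point function at distance $n$ by $\Delta_J(0,n)$, and \cite{FS81} gives a power-law lower bound for this function.
\end{remark}

The main step requires no homogeneity of the couplings. It says that, in the bulk, all boundary conditions are dominated by a bounded multiple of a single measure.

\begin{theorem}[Harnack inequality]\label{th.H}
For every $\beta>0$ and $\gamma\in(0,1)$, there exist $M,n_0<\infty$ such that the following holds. For any couplings $J$ in $[0,\beta]$ and any $n\ge n_0$, there is a probability measure $\nu=\nu_{n,J}$ such that
\begin{equation}\label{e.H}
\sup_{\bs}\P^{\bs}_{\La_n,J}[\cA]\le M\,\nu[\cA]+\frac2n
\end{equation}
for every event $\cA$ depending on the configuration in $\La_{n^\gamma}$. In particular, $J$ has at most $M$ extremal Gibbs measures.
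\end{theorem}

Finally, uniqueness gives the local structure of Gibbs states at low temperature.

\begin{corollary}\label{c.G}
Let $\beta\ge1$ and $\delta>0$ be such that $p:=1-4\sqrt\beta\,e^{-\beta\delta^2/2}>0$. Under the Gibbs measure of the XY model, the set of edges $xy$ with $\|\sigma_x-\sigma_y\|\le\delta$ stochastically dominates Bernoulli bond percolation with parameter $p$.
\end{corollary}

Disjoint blocks have disjoint edge sets, and $p\to1$ as $\beta\to\infty$. Hence the block domination of \cite[Corollary 3.1]{GdM} holds for $N=2$, with any block size. This solves \cite[Open Problem 3]{GdM}.

\medskip\noindent
\textbf{Idea of the proof.}
Each of the two coordinates of the spin carries an FK-Ising percolation. Together with the absolute values of the coordinates, they form a monotone model. A spin boundary condition conditions this model on the event that boundary vertices with opposite signs are not connected. This event is not monotone, and the only obvious lower bound on its probability is $e^{-Cn}$. We proceed in three steps.
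\begin{enumerate}
\item Keeping $k$ incoming clusters apart costs at most $n^{Ck}$, while $k$ clusters cross an annulus of radii $r<R$ with probability at most $(r/R)^{ck^2}$. Comparing the two exponents across scales shows that any boundary condition has a polynomial cost in the bulk. This plays the role of the uniform energy bound \cite[Theorem 1.5]{GdM} for harmonic maps, whose proof suggested such an iteration.
\item A polynomial cost spread over $\log n$ scales is bounded at most scales. Given the monotone model in an annulus, the inside feels the outside only through the signs of the crossing clusters, of which there are boundedly many. This gives Theorem \ref{th.H}.
\item Under any boundary condition, only boundedly many of a large family of distant regions have a long arm. By Theorem \ref{th.H}, this remains true on average if each region may choose its own worst boundary condition. Translation invariance then makes arms unlikely at the origin.
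\end{enumerate}

\noindent
\textbf{Related work.}
Theorem \ref{th.U} is the XY counterpart of the Aizenman--Higuchi theorem for the planar Ising model \cite{Aiz80,Hig81}, and Theorem \ref{th.Q} is the counterpart of its finite volume version \cite{CV12}. Several of our tools are borrowed. The cluster representation and its FKG property go back to Chayes \cite{Cha98}. See also Dub\'edat and Falconet \cite{DF22}, and D'Alimonte and Lammers \cite{DL26}, who use the monotone two-colour form. The spin-wave and relative entropy computations are those of the Mermin--Wagner argument of \cite{FP81}. The exponent $k^2$, and the coarse-graining that produces it, come from percolation theory \cite{Aiz97,ABNW}. Section \ref{s.G} uses the monotonicity of densities found by Cohen-Alloro and Peled \cite{CP20}.

\medskip\noindent
\textbf{Notations.}
We fix $\beta$ and couplings $J$ in $[0,\beta]$, and usually omit $J$. Constants, and the meaning of ``$n$ large'', depend only on $\beta$ and on the exponents $\gamma,\eps$ when present. They never depend on $J$ or on boundary conditions. In particular, estimates stated around the origin hold around any vertex. For real $r$ we write $\La_r=\La_{\lfloor r\rfloor}$. The Dirichlet energy of a function $f$ on a set of edges $F$ is
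\[
\DE_F(f):=\frac12\sum_{xy\in F}(f_x-f_y)^2 .
\]
The words increasing and decreasing are meant in the weak sense.

\section{A monotone random cluster representation}\label{s.FK}

The goal of this section is to define the monotone model and to prove crossing and mixing estimates for it, uniformly in its own boundary conditions.

\subsection{The representation}

A \emph{domain} $G$ is a finite subgraph $(V(G),E(G))$ of $\Z^2$ together with a set $\p G\subset V(G)$. Formula \eqref{e.XY} defines $\P_G^{\bs}$ on any domain. A domain $H$ is a \emph{subdomain} of $G$ if it is a subgraph of $G$, and $\p H$ contains every vertex of $H$ which lies in $\p G$ or is an endpoint of an edge of $E(G)\setminus E(H)$.

For integers $1\le r<R$, the annulus $A(r,R)$ is the domain with vertices $\{r\le|x|_\infty\le R\}$, edges $E(\La_R)\setminus E(\La_r)$ and boundary $\p\La_r\cup\p\La_R$.

Write
\[
\sigma_x=(\xi^1_x\sin a_x,\ \xi^2_x\cos a_x),\qquad a_x\in[0,\tfrac\pi2],\quad \xi^1_x,\xi^2_x\in\{\pm1\}.
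\]
If a coordinate of a boundary spin vanishes, we take its sign to be $+1$. Set
\[
K^1_{xy}(a)=J_{xy}\sin a_x\sin a_y,\qquad K^2_{xy}(a)=J_{xy}\cos a_x\cos a_y .
\]
We extend $\P^{\bs}_G$ to two percolation configurations $\omega^1,\omega^2\in\{0,1\}^{E(G)}$, called the two \emph{colours}, by giving $(a,\xi,\omega)$ the weight
\begin{equation}\label{e.ES}
\prod_{i=1,2}\ \prod_{xy\in E(G)}e^{-K^i_{xy}}\Big((e^{2K^i_{xy}}-1)\mathbf 1_{\xi^i_x=\xi^i_y}\Big)^{\omega^i_{xy}} .
\end{equation}
Summing over $\omega$ gives back \eqref{e.XY}. Given the spins, the edge variables are independent, and the law of $\omega^i_{xy}$ depends only on $J_{xy},\sigma_x,\sigma_y$.

Let $X=(a,\omega^1,\omega^2)$, and let $X_H$ be its restriction to a subdomain $H$. By \emph{$X$ outside $H$} we mean the variables $a_x$ for $x\notin V(H)\setminus\p H$ and $\omega^i_e$ for $e\notin E(H)$. A \emph{cluster} of colour $i$ in $H$ is a connected component of the graph $(V(H),\{e\in E(H):\omega^i_e=1\})$.

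A \emph{cluster boundary condition} is a triple $\zeta=(\bar a,P^1,P^2)$, where $\bar a\in[0,\frac\pi2]^{\p G}$ and $P^1,P^2$ are partitions of $\p G$. A partition is \emph{wired} if it has one block and \emph{free} if its blocks are singletons. Let $k(\omega,P)$ be the number of clusters of $\omega$ after the vertices in each block of $P$ are identified. With $a=\bar a$ on $\p G$, define
\begin{equation}\label{e.phi}
\phi^\zeta_G[dX]\propto\prod_{i=1,2}\Big(2^{k(\omega^i,P^i)}\prod_{e\in E(G)}e^{-K^i_e}(e^{2K^i_e}-1)^{\omega^i_e}\Big)\prod_{x\notin\p G}da_x .
\end{equation}
Three properties follow directly from \eqref{e.ES} and \eqref{e.phi}.
\begin{itemize}
\item[(M)] \emph{Markov property.} Given $X$ outside a subdomain $H$, the law of $X_H$ under $\phi_G^\zeta$ is $\phi_H^{\zeta'}$. Here $\zeta'$ consists of $a_{|\p H}$ and of the partitions induced on $\p H$ by $\zeta$ and the open edges outside $H$.
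\item[(F)] \emph{Finite energy.} Under $\phi_G^\zeta$, given all other variables, an edge is closed in both colours with probability at least $e^{-2K^1_e-2K^2_e}\ge e^{-2\beta}$.
\item[(C)] \emph{Conditioning.} The law of $X$ under $\P^{\bs}_G$ is $\phi_G^\zeta[\,\cdot\mid D]$, where $\bar a$ is read from $\bs$, both partitions are wired, and
\[
D:=\{\text{for $i=1,2$, no $\omega^i$-open path joins two vertices of $\p G$ with different $\xi^i$}\}.
\]
Given $X$, the signs $\xi^i$ are constant on clusters of colour $i$. They are independent and uniform on the clusters which do not meet $\p G$.
\end{itemize}

\subsection{Monotonicity}

We order configurations by declaring $X$ to increase when $a$ and $\omega^1$ increase and $\omega^2$ decreases. Likewise, $\zeta$ increases when $\bar a$ increases, $P^1$ gets coarser and $P^2$ gets finer. The extreme boundary conditions are
\[
+:=(\tfrac\pi2,\text{wired},\text{free}),\qquad -:=(0,\text{free},\text{wired}).
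\]
If $\bar a\equiv\frac\pi2$, then $K^2$ vanishes on edges meeting $\p G$, so $P^2$ plays no role. Hence, by (C), $\phi_G^+$ is the law of $X$ for the spin boundary condition $\bs\equiv(1,0)$. Similarly, $\phi^-_G$ corresponds to $\bs\equiv(0,1)$.

We use three classical facts.
\begin{itemize}
\item \emph{Griffiths' inequalities} \cite[Chapter 3]{FV17}. An Ising model with nonnegative pair couplings satisfies $\langle\xi_x\xi_y\rangle\ge0$ and $\mathrm{Cov}(\xi_x\xi_y,\xi_u\xi_v)\ge0$.
\item FK-Ising measures are positively associated, and are stochastically increasing in the couplings and in the wiring \cite{Gri06}.
\item \emph{The four functions theorem} \cite{KR80}. If nonnegative functions on a product of intervals satisfy $f_1(a)f_2(a')\le f_3(a\vee a')f_4(a\wedge a')$ for all $a,a'$, then $\int f_1\int f_2\le\int f_3\int f_4$. In particular, a log-supermodular density is positively associated.
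\end{itemize}

\begin{lemma}\label{l.mon}
For every domain $G$ and every $\zeta$:
\begin{itemize}
\item[i)] $\phi_G^\zeta$ is positively associated, and $\phi^-_G\preceq\phi_G^\zeta\preceq\phi_G^+$.
\item[ii)] If $H$ is a subdomain with $V(H)\cap\p G=\emptyset$, the law of $X_H$ under $\phi^\zeta_G$ has an increasing density with respect to its law under $\phi_G^-$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Z^P_G(K)$ be the Ising partition function on $G$ with couplings $K$, restricted to signs which are constant on each block of $P$. Under $\phi^\zeta_G$, the density of $(a_x)_{x\notin\p G}$ is proportional to
\[
W^\zeta_G(a):=Z_G^{P^1}(K^1(a))\,Z_G^{P^2}(K^2(a)).
\]
Given $a$, the two colours are independent FK-Ising configurations.

Replace the constraint $P^i$ by a factor $\prod_{u,v\in\p G}\exp(L^i_{uv}(\xi_u\xi_v-1))$ with $L^i_{uv}\ge0$, and call $Z^i$ the resulting partition function. Write $\xi_e$ for the product of the signs at the ends of $e$. For distinct $x,y\in V(G)$, boundary vertices included,
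\[
\p_{a_x}\p_{a_y}\log Z^i=\sum_{e,e'}\mathrm{Cov}(\xi_e,\xi_{e'})\,\p_{a_x}K^i_e\,\p_{a_y}K^i_{e'}+\sum_e\langle\xi_e\rangle\,\p_{a_x}\p_{a_y}K^i_e\ \ge0 .
\]
Indeed, all first derivatives of $K^1$ are nonnegative, all those of $K^2$ are nonpositive, and the mixed derivatives of both are nonnegative. Griffiths' inequalities also give the signs of the mixed derivatives involving $L^i$. We find that $\log(Z^1Z^2)$ is supermodular in $(a,L^1,-L^2)$.

Now take $L^i_{uv}=L$ when $u,v$ lie in the same block of $P^i$ and $0$ otherwise, and let $L\to\infty$. If $\p G$ is split into two parts, with boundary conditions $\zeta\le\zeta'$ on the first and $\chi\le\chi'$ on the second, we obtain
\begin{equation}\label{e.super}
W_G^{\zeta',\chi}(a)\,W_G^{\zeta,\chi'}(a')\le W_G^{\zeta',\chi'}(a\vee a')\,W_G^{\zeta,\chi}(a\wedge a').
\end{equation}

When the second part is empty, \eqref{e.super} shows that $W^\zeta_G$ is log-supermodular and that $W_G^{\zeta'}/W_G^\zeta$ is increasing. So the law of $a$ is positively associated and increases with $\zeta$. The conditional law of $(\omega^1,-\omega^2)$ given $a$ is positively associated and increases with $(a,\zeta)$. This proves i).

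For ii), let $G'$ be obtained from $G$ by removing $E(H)$ and $V(H)\setminus\p H$, with boundary $\p G\sqcup\p H$. The values of $a$ on $\p H$ and the connections inside $H$ define a boundary condition $\chi(X_H)$ on $\p H$, which increases with $X_H$. Integrating out $G'$ in \eqref{e.phi}, we see that the density in ii) is proportional to
\[
\frac{\mathcal Z(\zeta,\chi(X_H))}{\mathcal Z(-,\chi(X_H))},\qquad\text{where }\ \mathcal Z(\zeta,\chi):=\int W_{G'}^{\zeta,\chi}(a)\,da .
\]
By \eqref{e.super} for $G'$ and the four functions theorem, this ratio increases with $\chi$.
\end{proof}

\subsection{Dirichlet energy estimates}

Write $\sigma_x=(\cos\theta_x,\sin\theta_x)$ and $\mathcal H(\theta)=\sum_{xy\in E(G)}J_{xy}\cos(\theta_x-\theta_y)$. Let $\E^0_G$ be the expectation with boundary condition $\theta\equiv0$. By the symmetry $\theta\mapsto-\theta$, every $g:V(G)\to\R$ satisfies
\begin{equation}\label{e.sw}
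\begin{split}
\E_G^0[\mathcal H(\theta)-\mathcal H(\theta+g)]&=\sum_{xy}J_{xy}\big(1-\cos(g_x-g_y)\big)\E^0_G[\cos(\theta_x-\theta_y)]\\
&\le\beta\,\DE_{E(G)}(g).
\end{split}
\end{equation}
Monotonicity turns this bound into two estimates valid for every $\zeta$.

\begin{lemma}[Barriers]\label{l.bar}
Let $F\subset E(G)$ and $f:V(G)\to[0,1]$. Assume that $f\in\{0,1\}$ on $\p G$ and at the endpoints of all edges of $E(G)\setminus F$. Let $\mathcal B^i(F,f)$ be the event that no $\omega^i$-open path with edges in $F$ joins $\{f=0\}$ to $\{f=1\}$. Then, for $i=1,2$ and every $\zeta$,
\[
\phi_G^\zeta\big[\mathcal B^i(F,f)\,\big|\,(\omega^1_e,\omega^2_e)_{e\notin F}\big]\ge\exp\big(-\pi^2\beta\,\DE_F(f)\big).
\]
\end{lemma}

\begin{proof}
The map $a\mapsto\frac\pi2-a$ exchanges the colours, so we may take $i=1$. Let $H$ be the subdomain with vertices $V(G)$, edges $F$ and boundary $\{f\in\{0,1\}\}$. The event is decreasing. By (M) and Lemma \ref{l.mon}, it is enough to bound its probability under $\phi_H^+$.

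Let $Z_0$ and $Z_\pi$ be the XY partition functions on $H$ with boundary angles $0$ and $\pi f$ respectively. Summing \eqref{e.ES} over the signs gives $\phi_H^+[\mathcal B^1(F,f)]=Z_\pi/Z_0$. A change of variables gives
\[
Z_\pi/Z_0=\E^0_H\big[e^{\mathcal H(\theta+\pi f)-\mathcal H(\theta)}\big].
\]
We conclude by Jensen's inequality and \eqref{e.sw}.
\end{proof}

\begin{lemma}[Changing the boundary condition]\label{l.ent}
Let $H$ be a subdomain of $G$, and let $f$ be a function equal to $1$ on $V(H)$ and to $0$ on $\p G$. Set $h=\frac{\pi^2}4\beta\,\DE_{E(G)}(f)$, and let $\mathsf m^\zeta$ be the law of $X_H$ under $\phi_G^\zeta$. Then, for every $\zeta$, every event $B$ and every $t>1$,
\begin{equation}\label{e.ent}
\|\mathsf m^\zeta-\mathsf m^-\|_{\mathrm{TV}}\le\sqrt{h/2},\qquad \mathsf m^\zeta[B]\le t\,\mathsf m^-[B]+\frac{h+\log2}{\log t}.
\end{equation}
\end{lemma}

\begin{proof}
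Let $\theta$ have boundary condition $0$. By \eqref{e.sw}, the relative entropy of the law of $\theta$ with respect to that of $\theta+\frac\pi2f$ is at most $h$. On $V(H)$, the latter field equals $\theta+\frac\pi2$, which is the XY model with boundary condition $(0,1)$. Since $X_H$ is obtained from the spins in $V(H)$ by a fixed kernel, we get $\mathrm{Ent}(\mathsf m^+|\mathsf m^-)\le h$.

Let $g=d\mathsf m^\zeta/d\mathsf m^-$. By Lemma \ref{l.mon}, the events $\{g>t\}$ are increasing, so $\mathsf m^\zeta[g>t]\le\mathsf m^+[g>t]$. For $t=1$ this yields
\[
\|\mathsf m^\zeta-\mathsf m^-\|_{\mathrm{TV}}=\mathsf m^\zeta[g>1]-\mathsf m^-[g>1]\le\|\mathsf m^+-\mathsf m^-\|_{\mathrm{TV}},
\]
and Pinsker's inequality gives the first bound. For $t>1$ we have $\mathsf m^-[g>t]\le1/t$, so the entropy inequality gives $\mathsf m^+[g>t]\le(h+\log2)/\log t$. The second bound follows from $\mathsf m^\zeta[B]\le t\,\mathsf m^-[B]+\mathsf m^\zeta[g>t]$.
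\end{proof}

\subsection{Counting crossing clusters}

A cluster in an annulus $A$ is \emph{crossing} if it meets both the inner and the outer boundary. Recall that clusters in $A$ use only the edges of $A$ and ignore wirings. Let $\cN^i(A)$ be the number of crossing clusters of colour $i$. Set $\cN(A)=\cN^1(A)+\cN^2(A)$ and $\cN(r,R)=\cN(A(r,R))$. Distinct crossing clusters contain distinct crossing clusters of any thinner annulus. Hence
\begin{equation}\label{e.Nmon}
\cN(r,R)\le\cN(r',R')\le16r'\qquad\text{for }r\le r'<R'\le R.
\end{equation}

\begin{lemma}\label{l.exp}
There is $q<1$ such that, for $A=A(r,R)$ with $R\ge\frac32r$, every $\zeta$, every $i$ and every integer $k\ge0$, one has $\phi_A^\zeta[\cN^i(A)\ge k]\le q^k$.
\end{lemma}

\begin{proof}
Take $i=1$. Order the vertices of $\p\La_r$ and reveal their clusters of colour $1$ one by one, until $k$ crossing clusters have been found. Suppose this happens, and let $U$ be the set of vertices of the revealed clusters. Condition on $U$, on $a_{|U}$, and on $\omega^1$ on all edges meeting $U$. It suffices to show that a further crossing exists with conditional probability at most $q$.

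Let $G$ be the domain obtained from $A$ by deleting $U$, with boundary $\p A\setminus U$. All edges between $U$ and $V(G)$ are closed in colour $1$. Sum \eqref{e.phi} over $\omega^2$. The conditional law of $(a,\omega^1)$ on $G$ is then its law under $\phi_G^{(\bar a,Q,\mathrm{free})}$, for some partition $Q$, reweighted by
\[
w(a)=\frac{Z_A^{P^2}(K^2(a))}{Z_G^{\mathrm{free}}(K^2(a))}\prod_{xy\in E(A):\,x\in U,\,y\notin U}e^{-K^1_{xy}(a)} .
\]
The ratio increases with the couplings. Indeed, its logarithmic derivative in $K_e$ is $\langle\xi_e\rangle_A^{P^2}-\mathbf 1_{e\in E(G)}\langle\xi_e\rangle_G^{\mathrm{free}}$, which is nonnegative by Griffiths' inequalities. Since $K^2$ decreases and $K^1$ increases with $a$, the function $w$ is decreasing. By positive association, the reweighting can only lower the probability of an $\omega^1$-crossing.

Now apply Lemma \ref{l.bar} in $G$, with $F=E(G)$ and $f_x=\min\{1,(|x|_\infty-r)/\lceil r/2\rceil\}$. The energy of $f$ is bounded by an absolute constant, so a crossing has probability at most $q:=1-e^{-C\beta}$.
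\end{proof}

We record two consequences. First, there is $\lambda>0$ such that
\begin{equation}\label{e.mgf}
\phi^\zeta_{A(r,R)}\big[e^{\lambda\cN(r,R)}\big]\le2\qquad\text{for }R\ge\tfrac32r .
\end{equation}
Second, applying the lemma with $k=1$ and (M) in successive dyadic annuli, for each colour separately, gives
\begin{equation}\label{e.arm}
\phi^\zeta_{A(r,R)}[\cN(r,R)\ge1]\le C(r/R)^c .
\end{equation}

\begin{lemma}\label{l.gauss}
There are $c_1>0$ and $\bar k<\infty$ such that, for $R\ge2r$, every real $k\ge\bar k$ and every $\zeta$,
\[
\phi^\zeta_{A(r,R)}[\cN(r,R)\ge k]\le(r/R)^{c_1k^2}.
\]
\end{lemma}

\begin{proof}
By \eqref{e.Nmon} and (M) in dyadic annuli, it is enough to prove the bound $e^{-ck^2}$ when $R=2r$. We may assume $k\le16r$. Let $b\ge32$ be a large constant, take $\bar k\ge100b$, and set $s=\lfloor br/k\rfloor$. Then $1\le s\le r/100$ and $k/b\le r/s\le2k/b$.

Consider the points $z\in s\Z^2$ with $z+\La_{2s}\subset\La_{2r}\setminus\La_r$, and the annuli $A_z=z+A(s,2s)$. There are at most $C(r/s)^2$ of them. A path crossing $A(r,2r)$ visits each level $|x|_\infty=t$ with $r+3s<t\le2r-3s$, and does so inside some $z+\La_s$. Each such box meets at most $3s$ levels. The path therefore crosses at least $r/(4s)$ of the annuli $A_z$. Distinct clusters of $A(r,2r)$ give distinct clusters of $A_z$, so
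\[
\cN(r,2r)\ge k\quad\Longrightarrow\quad\sum_z\cN(A_z)\ge\frac{kr}{4s}.
\]
Split the points $z$ into their $25$ classes modulo $5s$. Within a class the annuli are disjoint. By (M), \eqref{e.mgf} and Markov's inequality, the probability to be estimated is at most
\[
25\exp\Big(C\frac{r^2}{s^2}-\frac{\lambda kr}{100s}\Big)\le25\exp\Big(\frac{4Ck^2}{b^2}-\frac{\lambda k^2}{100b}\Big).
\]
Choose $b$ large, and then $\bar k$ large.
\end{proof}

\subsection{Mixing in the absence of arms}

The next lemma reduces Theorem \ref{th.Q} to an arm estimate under spin boundary conditions.

\begin{lemma}\label{l.mix}
For integers $1\le r<\ell<n$,
\[
\Delta_J(r,n)\le2\sup_{\bs}\P^{\bs}_{\La_n}[\cN(\ell,n)\ge1]+C(r/\ell)^c .
\]
\end{lemma}

\begin{proof}
Let $\Phi^\zeta_{\La_\ell}$ be the law obtained by sampling $X$ from $\phi^\zeta_{\La_\ell}$, merging its clusters according to the partitions of $\zeta$, and giving them independent uniform signs. Under $\P^{\bs}_{\La_n}$, condition on $X$ outside $\La_\ell$ and suppose that $\cN(\ell,n)=0$. Then $D$ puts no constraint on $X_{\La_\ell}$, and no cluster meeting $\La_\ell$ reaches $\p\La_n$. By (C) and (M), the configuration in $\La_\ell$ has law $\Phi^\zeta_{\La_\ell}$ for some $\zeta$. It thus suffices to prove
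\begin{equation}\label{e.Phi}
\|\Phi^\zeta_{\La_\ell}-\Phi^{\zeta'}_{\La_\ell}\|_{\La_r}\le C(r/\ell)^c\qquad\text{for all }\zeta,\zeta'.
\end{equation}

Let $\zeta_\rho$ be the boundary condition induced on $\La_\rho$ as in (M). By (M), it is a Markov chain as $\rho$ decreases. Given $\zeta_r$, the configuration in $\La_r$ has law $\Phi_{\La_r}^{\zeta_r}$.

Let $L$ be a large integer. Apply Lemma \ref{l.ent} with $G=\La_{L^2\rho}$, $H=\La_{L\rho}$ and $f$ affine in $\log|x|_\infty$ in between, so that $h\le C/\log L$. For $L$ large, any two boundary conditions on $G$ can be coupled so that $X_H$ agrees with probability at least $\frac34$. By \eqref{e.arm}, we may also assume that $\cN(\rho,L\rho)=0$ with probability at least $\frac34$. When both events occur, the two values of $\zeta_\rho$ agree. So the transition from $\zeta_{L^2\rho}$ to $\zeta_\rho$ contracts total variation by a factor $\frac12$. Iterating along $\rho=L^{2j}r$ gives \eqref{e.Phi}.
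\end{proof}

\section{The cost of a spin boundary condition}\label{s.cost}

The goal of this section is to show that, in the bulk, the conditioning on $D$ in (C) costs at most a power of $n$.

\begin{proposition}\label{pr.poly}
For every $\eps\in(0,1)$ there is $\kappa<\infty$ such that the following holds for $n$ large, with $m=\lfloor n^{1-\eps}\rfloor$. For every $\bs$ and every event $B$ depending on $X_{\La_m}$,
\[
\P^{\bs}_{\La_n}[B]\le\frac1n+n^\kappa\sup_\zeta\phi^\zeta_{\La_m}[B].
\]
\end{proposition}

\subsection{Separating boundary arcs}

Barriers for the two colours are monotone in opposite directions, so they cannot be combined by positive association. We place them on disjoint sets of edges instead.

\begin{lemma}\label{l.arcs}
Let $r\ge2$ and partition the cycle $\p\La_r$ into $k$ arcs. For every $\zeta$,
\[
\phi^\zeta_{\La_r}[\text{no open path of either colour joins two different arcs}]\ge r^{-C_1k},
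\]
where $C_1$ depends only on $\beta$.
\end{lemma}

\begin{proof}
We may assume $k\ge2$. For $x\in\La_r$, let $d_1(x)\le d_2(x)$ be the two smallest among the $\ell^1$-distances from $x$ to the $k$ arcs. Both functions are $1$-Lipschitz, and $1\le d_2\le4r$. The function $u=d_1/d_2$ vanishes on $\p\La_r$ and satisfies
\begin{equation}\label{e.u}
|u(x)-u(y)|\le2/d_2(x)\qquad\text{for }x\sim y .
\end{equation}

If $d_2(x)\le t$, then two points of different arcs lie within distance $t$ of $x$. Their distance along the cycle is at most twice their $\ell^1$-distance, hence at most $4t$. So $x$ is within distance $5t$ of an endpoint of an arc. This gives the first bound below, and the second follows by summing over dyadic $t$:
\begin{equation}\label{e.d2}
|\{x:d_2(x)\le t\}|\le Ckt^2\quad(t\ge1),\qquad\sum_{x\in\La_r}d_2(x)^{-2}\le Ck\log r .
\end{equation}

Let $F_0$ be the set of edges with an endpoint where $d_2<10$, so that $|F_0|\le Ck$. Among the remaining edges, let $F_1$ consist of those with an endpoint where $u<\frac14$, and $F_2$ of those with an endpoint where $u>\frac12$. By \eqref{e.u}, the three sets are disjoint.

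With $\psi(t)=\min\{1,\max\{0,t\}\}$, put $f_1=\psi(4u)$ and $f_2=\psi(4u-2)$, except at endpoints of edges of $F_0$, where we replace these values by their integer parts. A vertex with $0<f_i<1$ is not on $\p\La_r$ and has all its edges in $F_i$. Thus Lemma \ref{l.bar} applies to $(F_i,f_i)$. By \eqref{e.u} and \eqref{e.d2}, $\DE_{F_i}(f_i)\le Ck\log r$. Using (F) on $F_0$, we conclude that
\[
\{F_0\text{ is closed in both colours}\}\cap\mathcal B^1(F_1,f_1)\cap\mathcal B^2(F_2,f_2)
\]
has probability at least $r^{-C_1k}$.

Suppose that this event occurs and that an $\omega^i$-open path joins two different arcs. The path avoids $F_0$, so $d_2\ge10$ along it. Assign a nearest arc to each of its vertices. This arc changes along some edge $xy$, and then $d_2(x)\le d_1(y)+1\le d_1(x)+2$. So the path starts at $u=0$ and reaches $u\ge\frac45$.

If $i=1$, the portion up to the first vertex with $u\ge\frac14$ contradicts $\mathcal B^1(F_1,f_1)$. If $i=2$, consider the first vertex with $u\ge\frac34$ and the last vertex before it with $u\le\frac12$. The portion between them contradicts $\mathcal B^2(F_2,f_2)$.
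\end{proof}

The next lemma is where planarity enters.

\begin{lemma}\label{l.cost}
Let $2\le r<n$ be integers and let $k\ge1$ be real. For every $\bs$ and every event $B$ depending on $X_{\La_r}$,
\[
\P^{\bs}_{\La_n}\big[B\cap\{\cN(r,n)\le k\}\big]\le n^{C_1k}\sup_\zeta\phi^\zeta_{\La_r}[B].
\]
\end{lemma}

\begin{proof}
Let $A=A(r,n)$. Condition on $X_A$, with $\cN(A)\le k$. By (C) and (M), the law of $X_{\La_r}$ is $\phi^\zeta_{\La_r}[\,\cdot\mid D]$ for some $\zeta$, where $D$ is now seen as a condition on $X_{\La_r}$. We must show that $\phi^\zeta_{\La_r}[D]\ge n^{-C_1k}$.

Fix a colour $i$. Almost surely, each cluster of $A$ which meets $\p\La_n$ receives a single sign from $\bs$. We claim that signs can be given to the other clusters of $A$ in such a way that the resulting function $\hat\xi^i:V(A)\to\{\pm1\}$ changes sign at most $\cN^i(A)$ times around the cycle $\p\La_r$.

Call a vertex of $\p\La_r$ \emph{marked} if its cluster is crossing. If no vertex is marked, give the sign $+1$ to all the other clusters. Otherwise, let $x\neq y$ be vertices of $\p\La_r$ in the same cluster $\mathcal C$. Then one of the two open arcs between $x$ and $y$ contains no marked vertex outside $\mathcal C$. Indeed, suppose that each arc contains one. These two vertices are connected to $\p\La_n$ by paths avoiding $\mathcal C$, and the paths can be joined outside $[-n,n]^2$. Together with a path from $x$ to $y$ in $\mathcal C$, this gives two disjoint curves in the complement of $(-r,r)^2$ with interlaced endpoints on its boundary, which is impossible.

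Two things follow. A non-crossing cluster meets at most one gap between successive marked vertices. The marked vertices of a crossing cluster are consecutive among all marked vertices. Give each gap the sign of the marked vertex which precedes it, and give arbitrary signs to the clusters meeting neither boundary. This assignment is constant on clusters and proves the claim.

Cut $\p\La_r$ wherever $\hat\xi^1$ or $\hat\xi^2$ changes sign. This produces at most $k$ arcs. Suppose that the event of Lemma \ref{l.arcs} occurs for these arcs. An $\omega^i$-open path between two vertices of $\p\La_n$ splits into pieces in $A$ and pieces in $\La_r$, and $\hat\xi^i$ takes the same value at both ends of each piece. Hence $D$ occurs, and Lemma \ref{l.arcs} gives the required bound.
\end{proof}

\subsection{Proof of Proposition \ref{pr.poly} by iteration across scales}

By Lemma \ref{l.cost}, it suffices to find a constant $k_0$ such that
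\begin{equation}\label{e.few}
\P^{\bs}_{\La_n}[\cN(m,n)>k_0]\le1/n .
\end{equation}
One may then take $\kappa=C_1k_0$. Set
\[
k_{j+1}=k_j^{3/2},\qquad\eps_j=\frac{C_1+1}{c_1}\,k_j^{-1/2},
\]
and choose $k_0\ge\max\{\bar k,2\}$ so large that $\sum_{j\ge0}\eps_j\le\eps/2$. Let $j_*$ be the first index with $k_{j_*}\ge16n$, so that $j_*=O(\log\log n)$. Define radii from the outside inwards by
\[
r_{j_*}=n-1,\qquad r_j=\big\lfloor\tfrac12r_{j+1}n^{-\eps_j}\big\rfloor\quad(0\le j<j_*).
\]
For $n$ large, all of them are at least $4^{-j_*}(n-1)n^{-\eps/2}\ge m\geq 2$.

By \eqref{e.Nmon}, we always have $\cN(r_{j_*},n)\le k_{j_*}$ and $\cN(r_j,n)\le\cN(r_j,r_{j+1})$. Apply Lemma \ref{l.cost} at radius $r_{j+1}$ with $B=\{\cN(r_j,r_{j+1})>k_j\}$, and then (M) and Lemma \ref{l.gauss}. This gives
\[
\P^{\bs}_{\La_n}\big[\cN(r_j,n)>k_j,\ \cN(r_{j+1},n)\le k_{j+1}\big]\le n^{C_1k_{j+1}-c_1\eps_jk_j^2}=n^{-k_{j+1}} .
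\]
Summing over $j<j_*$ yields $\P^{\bs}_{\La_n}[\cN(r_0,n)>k_0]\le j_*n^{-2}\le1/n$. Since $\cN(m,n)\le\cN(r_0,n)$, this proves \eqref{e.few}. \qed

\section{The Harnack inequality}\label{s.H}

In this section we prove Theorem \ref{th.H}. We prove \eqref{e.H} for events $\cA$ depending on the extended configuration $(a,\xi,\omega)$ in $\La_{n^\gamma}$, as this form is needed in Section \ref{s.U}.

Let $\eps=(1-\gamma)/2$, and let $m$ and $\kappa$ be as in Proposition \ref{pr.poly}. Let $\mathcal R$ be the set of powers of $4$ in $[n^\gamma,m/4]$. For $n$ large, $|\mathcal R|\ge\frac\eps2\log n$. For $\rho\in\mathcal R$, set
\[
A_\rho=A(2\rho,3\rho),\qquad\widehat A_\rho=A(\rho,4\rho),
\]
and let $\mathsf m_\rho$ be the law of $X_{A_\rho}$ under $\phi^-_{\widehat A_\rho}$.

\medskip\noindent
\textbf{Step 1. The measure $\nu$.}
Let $\mathbf s\in\{\pm1\}^{\cN(A_\rho)}$ be the list of signs of the crossing clusters of $A_\rho$. We claim that, under $\P^{\bs}_{\La_n}$, the conditional law of the extended configuration in $\La_{2\rho}$ given $(X_{A_\rho},\mathbf s)$ does not depend on $\bs$.

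Indeed, fix $X_{A_\rho}$. In \eqref{e.ES}, the edges of $A_\rho$ now only impose that each cluster of $A_\rho$ has one sign. The rest of the weight is the product of an inner factor, from the edges of $\La_{2\rho}$, and an outer factor, from the edges of $A(3\rho,n)$. Among the clusters of $A_\rho$, the inner factor involves only those meeting $\p\La_{2\rho}$, and the outer factor only those meeting $\p\La_{3\rho}$. Once $\mathbf s$ is fixed, the two factors have no variable in common. The conditional law in $\La_{2\rho}$ is thus obtained by normalizing the inner factor, which does not involve $\bs$.

Call this law $\Gamma_\rho[\,\cdot\mid X_{A_\rho},\mathbf s]$. It is defined for every $\mathbf s$, since the inner factor is positive when all inner edges are closed. Define probability measures on configurations in $\La_{n^\gamma}$ by
\[
\nu_\rho[\cA]:=\int\mathsf m_\rho[dX]\;2^{-\cN(A_\rho)}\sum_{\mathbf s}\Gamma_\rho[\cA\mid X,\mathbf s],\qquad\nu:=\frac1{|\mathcal R|}\sum_{\rho\in\mathcal R}\nu_\rho .
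\]
They do not depend on $\bs$.

\medskip\noindent
\textbf{Step 2. Most scales are good.}
Fix $\bs$. By (C), (M) and Lemma \ref{l.mon} ii), the law of $X_{A_\rho}$ under $\P^{\bs}_{\La_n}$ has a density $g_\rho$ with respect to $\mathsf m_\rho$. For $T>1$, we call the scale $\rho$ \emph{bad} on the event
\[
B_\rho:=\{g_\rho(X_{A_\rho})>T\}\cup\{\cN(A_\rho)>T\}.
\]
This event depends on $\bs$, but the following bounds do not. By Markov's inequality and \eqref{e.mgf}, we have $\mathsf m_\rho[B_\rho]\le T^{-1}+2e^{-\lambda T}$. Apply Lemma \ref{l.ent} with $G=\widehat A_\rho$, $H=A_\rho$, $t=\sqrt T$ and $f$ piecewise affine in $|x|_\infty$, so that $h\le C$. We get
\[
\sup_\zeta\phi^\zeta_{\widehat A_\rho}[B_\rho]\le\delta(T):=\sqrt T\,\big(T^{-1}+2e^{-\lambda T}\big)+\frac C{\log T},
\]
and $\delta(T)\to0$ as $T\to\infty$. For $\rho'\ne\rho$, the event $B_{\rho'}$ depends only on $X$ outside $\widehat A_\rho$. By (M) and a union bound over subsets of $\mathcal R$, when $\delta(T)\le1$,
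\[
\sup_\zeta\phi^\zeta_{\La_m}[\text{at least half of the scales are bad}]\le\big(2\sqrt{\delta(T)}\big)^{|\mathcal R|}.
\]
Fix $T=T(\beta,\gamma)$ so large that this is at most $n^{-\kappa-1}$. Proposition \ref{pr.poly} then gives
\begin{equation}\label{e.bad}
\P^{\bs}_{\La_n}[\text{at least half of the scales are bad}]\le2/n .
\end{equation}

\medskip\noindent
\textbf{Step 3. Conclusion.}
We use Step 1 and bound the conditional probability of each $\mathbf s$ by $1$:
\[
\P^{\bs}_{\La_n}[\cA\cap B_\rho^c]\le\int_{B_\rho^c}\mathsf m_\rho[dX]\,g_\rho(X)\sum_{\mathbf s}\Gamma_\rho[\cA\mid X,\mathbf s]\le T2^T\nu_\rho[\cA].
\]
Outside the event in \eqref{e.bad}, we have $1\le\frac2{|\mathcal R|}\sum_\rho\mathbf 1_{B_\rho^c}$. Therefore
\[
\P^{\bs}_{\La_n}[\cA]\le\frac2n+\frac2{|\mathcal R|}\sum_{\rho\in\mathcal R}\P^{\bs}_{\La_n}[\cA\cap B^c_\rho]\le\frac2n+T2^{T+1}\nu[\cA].
\]
This is \eqref{e.H} with $M=T2^{T+1}$.

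Finally, let $\mu_1,\dots,\mu_k$ be distinct extremal Gibbs measures. They are mutually singular \cite[Chapter 6]{FV17}. So for any $\eta>0$ there are disjoint events $\cA_1,\dots,\cA_k$, depending on finitely many spins, with $\mu_j[\cA_j]\ge1-\eta$. Inside $\La_n$, each $\mu_j$ is a mixture of the measures $\P^{\bs}_{\La_n}$. Summing \eqref{e.H} over $j$ gives $k(1-\eta)\le M+2k/n$ for all large $n$. Hence $k\le M$. \qed

\section{Uniqueness and polynomial mixing}\label{s.U}

We now prove Theorem \ref{th.Q}, which contains Theorem \ref{th.U}. Fix $\gamma\in(0,1)$, let $\eps=(1-\gamma)/4$, and set
\[
\ell=\lfloor n^{\gamma+\eps}\rfloor,\qquad\ell'=\lfloor n^{\gamma+2\eps}\rfloor,\qquad m=\lfloor n^{1-\eps}\rfloor .
\]
Let $U_x$ be the event that $x+A(\ell,\ell')$ has a crossing cluster. By \eqref{e.arm}, there is $\alpha\in(0,\eps)$ such that, for $n$ large,
\begin{equation}\label{e.Ux}
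\sup_\zeta\phi^\zeta_{x+A(\ell,\ell')}[U_x]\le n^{-2\alpha}.
\end{equation}
Let $I=\{(3j\ell',0):1\le j\le n^\alpha\}$. For $n$ large, the boxes $x+\La_{\ell'}$, $x\in I$, are disjoint and contained in $\La_m$.

In the next lemma the couplings are still arbitrary. Note that the supremum is inside the sum.

\begin{lemma}\label{l.sum}
For $n$ large, $\ \sum_{x\in I}\sup_{\bs}\P^{\bs}_{\La_n}[U_x]\le C$.
\end{lemma}

\begin{proof}
Let $S=\sum_{x\in I}\mathbf 1_{U_x}$. By (M) and \eqref{e.Ux}, for every integer $s\ge1$ and every $\zeta$,
\[
\phi^\zeta_{\La_m}[S\ge s]\le|I|^sn^{-2\alpha s}\le n^{-\alpha s}.
\]
Take $s=\lceil(\kappa+1)/\alpha\rceil$, with $\kappa$ from Proposition \ref{pr.poly}. Then $\P^{\bs}_{\La_n}[S\ge s]\le2/n$ for every $\bs$. The Harnack inequality with exponent $1-\eps$ gives
\[
\sup_{\bs}\P^{\bs}_{\La_n}[U_x]\le M\,\nu\big[U_x\cap\{S<s\}\big]+\frac4n .
\]
The measure $\nu$ is the same for all $x$, and $\sum_{x\in I}\mathbf 1_{U_x\cap\{S<s\}}\le s$. So the sum is at most $Ms+4$.
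\end{proof}

\begin{proof}[Proof of Theorem \ref{th.Q}]
Constant couplings are a special case of the random setting. Let
\[
p_x(J):=\sup_{\bs}\P^{\bs}_{x+\La_{2n},J}[U_x].
\]
Like $\Delta_J$, this is a continuous function of finitely many couplings. For $x\in I$ we have $\La_n\subset x+\La_{2n}$, so the spatial Markov property of the XY model gives $p_x(J)\le\sup_{\bs}\P^{\bs}_{\La_n,J}[U_x]$. Since the law of $J$ is translation invariant, $\mathbf E[p_x]$ does not depend on $x$. By Lemma \ref{l.sum},
\[
\mathbf E[p_0]\le C/|I|\le Cn^{-\alpha}.
\]
By \eqref{e.Nmon}, $\{\cN(\ell,2n)\ge1\}\subset U_0$. Lemma \ref{l.mix} therefore gives
\[
\mathbf E[\Delta_J(n^\gamma,2n)]\le2\,\mathbf E[p_0]+C(n^\gamma/\ell)^c\le Cn^{-c}.
\]
The quantity $\Delta_J(r,n)$ increases with $r$ and decreases with $n$. Applying the last bound at $\lfloor n/2\rfloor$ with a slightly larger $\gamma$, and enlarging $C$ to cover small $n$, proves the stated estimate.

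For each fixed $r$, it follows that $\Delta_J(r,n)$ decreases to $0$ almost surely as $n\to\infty$. Two Gibbs measures $\mu,\mu'$ for $J$ are mixtures of the measures $\P^{\bs}_{\La_n,J}$ inside $\La_n$, so $\|\mu-\mu'\|_{\La_r}\le\Delta_J(r,n)$ for all $n\ge r$. Hence $\mu=\mu'$.
\end{proof}

\section{Small gradients at low temperature}\label{s.G}

In this section we prove Corollary \ref{c.G}. The XY measure on $\La_n$ with free boundary conditions is a mixture of the measures $\P^{\bs}_{\La_n}$. By Theorem \ref{th.Q}, it converges to the Gibbs measure in total variation on every box. So it is enough to prove the domination for the free measure on $\La_n$.

For $e=xy$, let $t_e\in[0,\pi]$ be the angle between $\sigma_x$ and $\sigma_y$. Up to a constant, the weight of $e$ is
\[
w(t_e)=e^{\beta(\cos t_e-1)}=e^{-\frac\beta2\|\sigma_x-\sigma_y\|^2}.
\]
With $\eta=e^{-\beta\delta^2/2}$, write $w=w_0+w_1$, where $w_0=\min\{w,\eta\}$ and $w_1=(w-\eta)_+$. Both functions are continuous and decreasing. Introduce variables $b_e\in\{0,1\}$ through the joint weight $\prod_ew_{b_e}(t_e)$. If $b_{xy}=1$, then $\|\sigma_x-\sigma_y\|\le\delta$ almost surely. It thus suffices to show that
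\begin{equation}\label{e.b}
\P\big[b_e=0\,\big|\,(b_{e'})_{e'\ne e}\big]\le4\sqrt\beta\,\eta .
\end{equation}

Fix $e=xy$ and $(b_{e'})_{e'\ne e}$. Integrate $\prod_{e'\ne e}w_{b_{e'}}(t_{e'})$ over all spins except $\sigma_x$ and $\sigma_y$. By $O(2)$ invariance, the result is a function $g(t_e)$. This function is decreasing. For a single edge weight this is shown in \cite{CP20}, and we include the short reflection argument, which allows edge-dependent weights.

Let $0\le t<t'\le\pi$. Write $\sigma_z=(\cos\vartheta_z,\xi_z\sin\vartheta_z)$ with $\vartheta_z\in[0,\pi]$ and $\xi_z=\pm1$, and fix $\vartheta_x=\frac{t'+t}2$ and $\vartheta_y=\frac{t'-t}2$. Then $t_e=t$ if $\xi_x=\xi_y$, and $t_e=t'$ otherwise. Given $\vartheta$, the angle along an edge $zz'$ is smallest when $\xi_z=\xi_{z'}$. The weight of this edge therefore has the form $u_{zz'}+v_{zz'}\xi_z\xi_{z'}$ with $u_{zz'},v_{zz'}\ge0$. Expanding the product shows that
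\[
g(t)-g(t')=\frac12\int\sum_\xi\xi_x\xi_y\prod_{zz'\ne e}(u_{zz'}+v_{zz'}\xi_z\xi_{z'})\prod_{z\ne x,y}d\vartheta_z\ \ge0 .
\]

Since $w$ and $g$ are both decreasing, Chebyshev's integral inequality bounds the left-hand side of \eqref{e.b} as follows:
\[
\frac{\int_0^\pi w_0g}{\int_0^\pi wg}\le\frac{\eta\int_0^\pi g}{\frac1\pi\int_0^\pi w\int_0^\pi g}=\frac{\pi\eta}{\int_0^\pi w}.
\]
For $\beta\ge1$, we have $\int_0^\pi w\ge\int_0^{1/\sqrt\beta}(1-\frac\beta2t^2)\,dt=\frac5{6\sqrt\beta}$. As $\frac{6\pi}5<4$, this proves \eqref{e.b}. \qed

\section{Open problems}

\begin{OP}
Are there couplings in $[0,\beta]$ with more than one Gibbs measure? Natural candidates are couplings which are much stronger in the radial direction than in the angular one, since these should attract a vortex to the origin.
\end{OP}

\begin{OP}
Extend Theorem \ref{th.U} to non-planar finite range ferromagnetic interactions on $\Z^2$. This requires a substitute for Lemma \ref{l.cost}.
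\end{OP}

\begin{OP}
Is every Gibbs measure of the XY model on $\Z^3$ translation invariant? There one has to show that vortex lines cannot be pinned; see the discussion of vortex boundary conditions in \cite{FP83}.
\end{OP}

\begin{thebibliography}{ABNW99}

\bibitem[Aiz80]{Aiz80} M. Aizenman. Translation invariance and instability of phase coexistence in the two dimensional Ising system. \emph{Comm. Math. Phys.} 73, 1980.

\bibitem[Aiz97]{Aiz97} M. Aizenman. On the number of incipient spanning clusters. \emph{Nuclear Phys. B} 485, 1997.

\bibitem[ABNW99]{ABNW} M. Aizenman, A. Burchard, C. M. Newman and D. B. Wilson. Scaling limits for minimal and random spanning trees in two dimensions. \emph{Random Structures Algorithms} 15, 1999.

\bibitem[BFL77]{BFL77} J. Bricmont, J.-R. Fontaine and L. J. Landau. On the uniqueness of the equilibrium state for plane rotators. \emph{Comm. Math. Phys.} 56, 1977.

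\bibitem[Cha98]{Cha98} L. Chayes. Discontinuity of the spin-wave stiffness for the two-dimensional XY model. \emph{Comm. Math. Phys.} 197, 1998.

\bibitem[CP20]{CP20} O. Cohen-Alloro and R. Peled. Rarity of extremal edges in random surfaces and other theoretical applications of cluster algorithms. \emph{Ann. Appl. Probab.} 30, 2020. arXiv:1711.00259.

\bibitem[CV12]{CV12} L. Coquille and Y. Velenik. A finite-volume version of Aizenman--Higuchi theorem for the 2d Ising model. \emph{Probab. Theory Related Fields} 153, 2012.

\bibitem[DL26]{DL26} L. D'Alimonte and P. Lammers. Free energy analyticity of the disordered XY model and Debye screening in the 2D Coulomb gas. arXiv:2603.28734, 2026.

\bibitem[DHY26]{DHY} J. Ding, F. Huang and P. Yang. Exponential decay for the two-dimensional Heisenberg model. arXiv:2611.04908, 2026.

\bibitem[DS75]{DS75} R. L. Dobrushin and S. B. Shlosman. Absence of breakdown of continuous symmetry in two-dimensional models of statistical physics. \emph{Comm. Math. Phys.} 42, 1975.

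\bibitem[DF22]{DF22} J. Dub\'edat and H. Falconet. Random clusters in the Villain and XY models. arXiv:2210.03620, 2022.

\bibitem[FV17]{FV17} S. Friedli and Y. Velenik. \emph{Statistical Mechanics of Lattice Systems}. Cambridge University Press, 2017.

\bibitem[FP81]{FP81} J. Fr\"ohlich and C.-E. Pfister. On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems. \emph{Comm. Math. Phys.} 81, 1981.

\bibitem[FP83]{FP83} J. Fr\"ohlich and C.-E. Pfister. Spin waves, vortices, and the structure of equilibrium states in the classical XY model. \emph{Comm. Math. Phys.} 89, 1983.

\bibitem[FS81]{FS81} J. Fr\"ohlich and T. Spencer. The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. \emph{Comm. Math. Phys.} 81, 1981.

\bibitem[GdM26]{GdM} C. Garban and N. de Montgolfier. Regularity theory for lattice based harmonic maps and low temperature Gibbs measures of the spin-$O(N)$ model. arXiv:2610.16833, 2026.

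\bibitem[Gri06]{Gri06} G. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.

\bibitem[KR80]{KR80} S. Karlin and Y. Rinott. Classes of orderings of measures and related correlation inequalities. I. Multivariate totally positive distributions. \emph{J. Multivariate Anal.} 10, 1980.

\bibitem[MMP78]{MMP78} A. Messager, S. Miracle-Sol\'e and C.-E. Pfister. Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model. \emph{Comm. Math. Phys.} 58, 1978.

\bibitem[Ope26]{OAI} OpenAI. Exponential decay in two-dimensional classical $O(n)$ models. Preprint, \texttt{github.com/openai/math}, 2026.

\end{thebibliography}

\end{document}
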